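# Random Quadratic Systems Are Hard on Average under Quasi-Cyclic Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a reduction from a decoding problem to the average-case multivariate quadratic (MQ) problem, with uniformly random equations and a uniformly random planted solution. The assumption is that random binary quasi-cyclic codes of index two, with $N^\gamma$ errors per block of length $N$, have pseudorandom syndromes. This is low-noise Ring-LPN with a single sample. We show that a random system of $m$ quadratic polynomials in $n$ variables over $\mathbb F_2$ is then pseudorandom, and one-way when $m\ge n$, for all $m\le n^\theta$ with $\theta<2-12\gamma+8\gamma^2$. One assumption, with $\gamma=1/12$, covers every linear number of equations. Letting $\gamma$ tend to zero covers $m\le n^{2-\varepsilon}$, and the exponent two cannot be improved. The reduction preserves subexponential security, and the pseudorandomness extends to finite fields of characteristic two.

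*Keywords:* Multivariate quadratic equations, Average-case hardness, Ring-LPN, Quasi-cyclic codes, Group-sparse noise, Pseudorandom generators

## 1 Introduction

The difficulty of solving random quadratic equations over a finite field is one of the main assumptions of post-quantum cryptography. It underlies the stream cipher QUAD (Berbain et al., 2006), identification schemes (Sakumoto et al., 2011) and signatures (Benadjila et al., 2024). The problem is NP-complete in the worst case (Fraenkel and Yesha, 1979), but these applications need it to be hard for uniformly random equations. The evidence for that comes from the study of algorithms and from public challenges (Yasuda et al., 2015). A natural question follows: can the hardness of random MQ be deduced from an established average-case assumption of a different kind? We know of no such deduction, even for $m=n$ equations. In this paper we obtain one from a code-based assumption, up to the optimal exponent for the number of equations.

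Several connections between decoding and MQ are known. Zajac (2017) and Meneghetti et al. (2023) translate one problem into the other instance by instance, and these translations do not produce uniformly random instances. Liu et al. (2024) reduce learning parity with noise (LPN) to its regular-noise variant, which can be written as a quadratic system (Briaud and Øygarden, 2023). Each equation of that system is a product of two affine forms, so it is easily told apart from a random one. Dao et al. (2024) use LPN and under-determined MQ together, as two separate assumptions.

Our starting point is that an LPN sample with noise rate $\eta$ is an affine form that vanishes at the secret with probability $1-\eta$. A product of two such forms fails to vanish with probability $\eta^2$. Hence any combination of far fewer than $\eta^{-2}$ products is likely to be an exact quadratic equation for the secret. Arora and Ge (2011) use equations of this type to attack structured noise, whereas we use them to generate instances. The obstacle is that LPN in dimension $n$ can be hard only if $\eta\gg1/n$. The budget is therefore $o(n^2)$ products, while building $m\ge n$ random equations one at a time takes about $mn$.

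We stay within the budget by making the equations pseudorandom instead of random. Their coefficient array is a low-rank term plus a sparse term, as in the trapdoored matrices of Vaikuntanathan and Zamir (2025) and Braverman and Newman (2025). In our array the sparse term is *group-sparse*: the $m$ equations share one support, and so they share the same products. Noise with shared support is also the subject of the stationary syndrome decoding assumption of Kolesnikov et al. (2025). We derive the version that we need from quasi-cyclic decoding. The low-rank term is a middle product of two polynomials, in the sense of Roşca et al. (2017). In a Chinese-remainder basis it needs a nearly linear number of products.

The price is that our assumption is the quasi-cyclic one, at low noise. We do not obtain the result from unstructured LPN. The reduction is non-uniform and its polynomial loss is large, so it has no bearing on concrete parameter choices.

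Section 2 defines the two problems. Section 3 constructs the group-sparse noise, and Section 4 gives the reduction. The main results are in Section 5, and Section 6 concludes. Proofs are collected in the Appendix. Apart from elementary facts, they use only the Goldreich–Levin theorem.

## 2 The model

### 2.1 The MQ problem

Write $\mathbb F=\mathbb F_2$, and take logarithms in base two. The letter $U$ denotes a uniform element of the relevant set, independent of everything else. The advantage of a Boolean circuit $\mathcal D$ in distinguishing $X$ from $Y$ is $|\mathbb E\mathcal D(X)-\mathbb E\mathcal D(Y)|$. A distinguishing problem is *$\lambda$-secure* if every circuit of size at most $2^\lambda$ has advantage at most $2^{-\lambda}$. The usual notion of indistinguishability by polynomial-size circuits is $\omega(\log n)$-security.

Let $\mathcal Q_{n,m}$ be the set of maps $\mathbb F^n\to\mathbb F^m$ whose coordinates are multilinear polynomials of degree at most two. Let $P\in\mathcal Q_{n,m}$ and $s\in\mathbb F^n$ be uniform and independent. The problem $\mathrm{MQ}(n,m)$ is to distinguish
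$$(P,P(s))\qquad\text{from}\qquad(P,U).$$
Its search version asks, given $(P,P(s))$, for any $x$ with $P(x)=P(s)$.

If $m>n(n+1)/2$, some nontrivial linear combination of the coordinates of $P$ is constant. Gaussian elimination then distinguishes with advantage at least $1/2$. So hardness can hold only up to a quadratic number of equations.

### 2.2 The decoding assumption

Let $R_N=\mathbb F[X]/(X^N-1)$, identified with $\mathbb F^N$ through its coefficients. For $\tau\ge0$, let $\Pi(\tau)$ be the law of a vector with independent coordinates, each the parity of a Poisson variable of mean $\tau$. This is Bernoulli noise of rate $(1-e^{-2\tau})/2\le\tau$. The parametrization is convenient because the sum of independent $\Pi(\tau)$ and $\Pi(\tau')$ vectors has law $\Pi(\tau+\tau')$.

Let $a\in R_N$ be uniform, and let $u,v\in R_N$ have law $\Pi(t/N)$, all three independent. The problem $\mathrm{QC}(N,t)$ is to distinguish
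$$(a,\,au+v)\qquad\text{from}\qquad(a,U).$$
The element $au+v$ is the syndrome of about $2t$ errors for a random quasi-cyclic code of index two.

**Assumption 2.1 (Quasi-cyclic decoding with exponent $\gamma$).** *There is a set of lengths that meets $[x/2,x]$ for every large $x$, and along which $\mathrm{QC}(N,N^\gamma)$ is $\lambda(N)$-secure with $\lambda(N)=\omega(\log N)$.*

The set of lengths may be the primes, for instance. Only one sample and only polynomial hardness are assumed. The assumption becomes stronger as $\gamma$ decreases.

### 2.3 Examples

**Low-noise Ring-LPN.** LPN over polynomial rings was used for authentication by Heyse et al. (2012). Versions with very few errors, including quasi-cyclic ones, are the basis of efficient pseudorandom correlation generators (Boyle et al., 2019, 2020; Bombar et al., 2023). In this regime the attacks that we know take time exponential in $t$.

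**Errors of fixed weight.** The encryption scheme HQC (Aguilar-Melchor et al., 2018) uses errors $u,v$ of fixed weight $\omega$, of order $\sqrt N$. The parity of the syndrome is then determined by $a$, and the assumption compares $au+v$ with a uniform element of that parity. Appendix A.7 shows that this form, with $\omega=\lfloor N^{\gamma'}\rfloor$, implies Assumption 2.1 for every $\gamma>\gamma'$. Our results need $\gamma<0.088$, which is well below the noise used in HQC.

## 3 The group-sparse noise

In this section $n\ge2$ and $\lambda$ are integers with $C_0\log n\le\lambda\le n$, where $C_0$ is a large absolute constant. All objects have size bounded by a fixed polynomial in $n$. We write $X\approx Y$ if every circuit of size at most $2^\lambda-n^C$ has advantage at most $n^C2^{-\lambda}$. Here $C$ is an absolute constant, which increases finitely many times in the proofs, and $C_0$ is chosen last.

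The relation $\approx$ is preserved by polynomial-size computations and by polynomially many hybrid steps. Independent random choices made by a distinguisher can be fixed by averaging, so their laws need not be efficiently samplable.

Conditioning the noise on a likely event can destroy pseudorandomness. The first lemma, a form of indistinguishability amplification by sums (Maurer and Tessaro, 2009), shows that adding independent copies restores it.

**Lemma 3.1.** *Let $a$ be a random string, and let $L_a$ be an $\mathbb F$-linear map computable from $a$ in polynomial size. Let $\xi$ be independent of $a$, with $(a,L_a\xi)\approx(a,U)$. Let $E$ be a set with $\Pr(\xi\in E)\ge3/4$. If $\xi_1,\dots,\xi_\lambda$ are independent copies of $\xi$ conditioned on $E$, independent of $a$, then*
$$\big(a,\,L_a(\xi_1+\dots+\xi_\lambda)\big)\approx(a,U).$$

Call a random sequence $f=(f_1,\dots,f_K)$ of vectors in $\mathbb F^d$ *$\rho$-sparse* if
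$$\Pr(f_i\ne0)\le\rho,\qquad \Pr(f_i\ne0,\ f_j\ne0)\le\rho^2\quad(i\ne j).$$
The definition concerns whole blocks $f_i$ and places no restriction on the values inside a nonzero block.

Let $\mathcal P_k$ be the space of polynomials over $\mathbb F$ of degree less than $k$. For a linear functional $h$ on $\mathcal P_{N-d}$ and $\sigma\in\mathcal P_{N-2d+1}$, define the middle product
$$H(h,\sigma)=\big(h(\sigma),h(X\sigma),\dots,h(X^{d-1}\sigma)\big)\in\mathbb F^d.$$

**Proposition 3.1.** *Suppose that $\mathrm{QC}(N,t)$ is $\lambda$-secure, with $N\le n^2$ and $t\ge1$. Let $d\ge1$ be an integer with*
$$\rho:=9\lambda^2t^2d/N\le1/4.$$
*For every $K\le n^3$ there is a $\rho$-sparse $f\in(\mathbb F^d)^K$ such that*
$$\big(h_i,\ H(h_i,\sigma)+f_i\big)_{i\le K}\approx U,$$
*where the $h_i$ and $\sigma$ are uniform, and $h_1,\dots,h_K,\sigma,f$ are independent.*

The proof produces many samples from one by taking sparse combinations, following Alekhnovich (2003) and Döttling (2015). For $d=1$ the proposition gives LPN samples in dimension $N-1$. For large $d$ it gives $d$ output bits per sample, with one noise event for all of them.

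The modulus $X^N-1$ no longer appears in $H$. We are therefore free to compute $H$ modulo a polynomial that has only small factors.

**Proposition 3.2.** *Under the hypotheses of Proposition 3.1, put $M=N-d$. There is a bilinear map $\Psi:\mathbb F^M\times\mathbb F^M\to\mathbb F^d$ of the form*
$$\Psi(\alpha,\beta)=\sum_{(\mu,\nu)\in\Gamma}\psi_{\mu\nu}\,\alpha_\mu\beta_\nu,\qquad \psi_{\mu\nu}\in\mathbb F^d,\qquad|\Gamma|\le M(\log M+3),$$
*such that, for the same $f$ and independent uniform $\alpha_1,\dots,\alpha_K,\beta\in\mathbb F^M$,*
$$\big(\alpha_i,\ \Psi(\alpha_i,\beta)+f_i\big)_{i\le K}\approx U.$$

Two features of this statement matter. The map $\Psi$ uses only $O(M\log M)$ products, whatever the value of $d$. Also, both of its arguments are uniform on the whole of $\mathbb F^M$, so their coordinates can be replaced by separate LPN samples.

## 4 The planted system and the reduction algorithm

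The reduction uses the decoding problem at two lengths.

**Assumption 4.1.** *The integers $n\ge2$, $m\ge1$, $\lambda\ge C_0\log n$, $N_1$, $N_2$ and the reals $t_1,t_2\ge1$ satisfy $n/2\le N_1\le n$ and*
$$C_0\,\lambda^7t_1^4t_2^2\,m\ \le\ N_2\ \le\ \frac{n^2}{C_0\,\lambda^4t_1^4\log n}.\tag{4.1}$$
*Moreover, $\mathrm{QC}(N_1,t_1)$ and $\mathrm{QC}(N_2,t_2)$ are $\lambda$-secure.*

The upper bound in (4.1) limits the number of products in the low-rank term. The lower bound limits the number in the sparse term. Put
$$\eta=\frac{9\lambda^2t_1^2}{N_1},\qquad\rho=\frac{9\lambda^2t_2^2m}{N_2},\qquad M=N_2-m.$$
By (4.1), $n\ge C_0\lambda^5t_1^4$. Hence $\lambda\le n$, and both $\eta$ and $\rho$ are at most $1/4$.

Apply Proposition 3.1 with $(N,t,d)=(N_1,t_1,1)$. Append independent uniform coordinates to the samples and to the secret, to reach dimension $n$. This gives
$$(w_i,b_i)_i\approx U,\qquad b_i=\langle w_i,s\rangle+e_i,\tag{4.2}$$
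where the $w_i$ and $s$ are uniform in $\mathbb F^n$, the sequence $e$ is $\eta$-sparse, and all of these are independent. We index these samples by six disjoint sets:

- $\mathcal A$ and $\mathcal B$, each a copy of $\{1,\dots,M\}$;
- $\mathcal I$ and $\mathcal J$, each of size $2n$;
- $\mathcal G=\{1,\dots,m\}\times\{1,2,3\}$;
- a test set $\mathcal T$ of size $\lambda$.

Next, apply Proposition 3.2 with $(N,t,d)=(N_2,t_2,m)$ and $K=2n$. This gives $\Psi$, $\Gamma$ and a $\rho$-sparse sequence $f$, which we index by $\mathcal I$. Finally, write $\mathrm{Maj}(y_1,y_2,y_3)=y_1y_2+y_1y_3+y_2y_3$.

**Algorithm 1 (The reduction).** *Input:* pairs $(w_i,b_i)$, and a circuit $\mathcal S$ that attempts to solve quadratic systems.

1. Form the affine functions $\ell_i(x)=\langle w_i,x\rangle+b_i$.
2. For each $j\in\mathcal J$, draw independent copies $f^{(j,1)},\dots,f^{(j,\lambda)}$ of $f$. Set $F_{ij}=\sum_{l\le\lambda}f^{(j,l)}_i\in\mathbb F^m$ for $i\in\mathcal I$.
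3. Expand, as an element of $\mathcal Q_{n,m}$,
$$Q=\Psi(\ell_{\mathcal A},\ell_{\mathcal B})+\sum_{i\in\mathcal I,\,j\in\mathcal J}F_{ij}\,\ell_i\ell_j+\Big(\mathrm{Maj}(\ell_{(k,1)},\ell_{(k,2)},\ell_{(k,3)})\Big)_{k\le m}.\tag{4.3}$$
4. Compute $\hat x=\mathcal S(Q)$. Accept if $\ell_i(\hat x)=0$ for every $i\in\mathcal T$.

On input (4.2) we have $\ell_i(s)=e_i$. Every term of (4.3) is a product of two different forms, so it vanishes at $s$ unless both samples are noisy. The first two parts of (4.3) make the quadratic coefficients pseudorandom. The majority terms randomize the linear coefficients, which could otherwise reveal information about the noise.

## 5 Theoretical properties

### 5.1 Distribution of the planted system

Let $Q^*$ be uniform among the maps in $\mathcal Q_{n,m}$ that vanish at $s$. Up to adding a uniform constant, $Q^*$ is the search instance of Section 2.1. The first theorem shows that Algorithm 1 simulates it, even for an observer who knows $s$.

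**Theorem 5.1.** *Suppose that Assumption 4.1 holds, and run Algorithm 1 on the samples (4.2). There is an event $\mathcal E$, with $\Pr(\mathcal E)\ge1/2$, on which $Q(s)=0$ and $e_i=0$ for all $i\in\mathcal T$. Conditionally on $\mathcal E$,*
$$(s,Q)\approx(s,Q^*).$$

It is important that the conclusion holds conditionally on $\mathcal E$. An unconditional comparison would lose $\Pr(\mathcal E^c)$, which is not negligible. It would then say nothing about solvers with a small success probability.

### 5.2 Hardness of the MQ problem

**Theorem 5.2.** *There are absolute constants $C_0,c_0>0$ such that, under Assumption 4.1, $\mathrm{MQ}(n,m)$ is $c_0\lambda$-secure. If in addition $m\ge n$, then no circuit of size at most $2^{c_0\lambda}$ solves the search version with probability greater than $2^{-c_0\lambda}$.*

The passage from search to decision in the proof is that of Berbain et al. (2006). Choosing the two lengths in (4.1) gives the asymptotic result.

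**Corollary 5.1.** *Suppose that Assumption 2.1 holds with $0<\gamma<(3-\sqrt7)/4\approx0.0886$, and fix*
$$\theta<2-12\gamma+8\gamma^2.$$
*For every $m\le n^\theta$, the problem $\mathrm{MQ}(n,m)$ is $\omega(\log n)$-secure. When also $m\ge n$, polynomial-size circuits solve the search version with negligible probability. If Assumption 2.1 holds with $\lambda(N)=N^{\Omega(1)}$, both conclusions hold with security $n^{\Omega(1)}$.*

The bound on $\gamma$ is exactly the condition for $\theta>1$ to be allowed. For $\gamma=1/12$ we may take any $\theta<19/18$. This covers $m=2n$, the setting of QUAD, and the identification scheme of Sakumoto et al. (2011) with $m=n$.

If Assumption 2.1 holds for every $\gamma>0$, a random quadratic map is a pseudorandom generator with output length $n^{2-\varepsilon}$, for every $\varepsilon>0$. By Section 2.1 the exponent two is optimal. With still lower noise, the remaining gap is polylogarithmic.

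**Corollary 5.2.** *Suppose that Assumption 2.1 holds with $N^\gamma$ replaced by $\log^cN$, for a constant $c>1$. Then $\mathrm{MQ}(n,m)$ is $\omega(\log n)$-secure for all $m\le n^2/\log^{10c+25}n$.*

### 5.3 Extending the result to fields of characteristic two

Over $\mathbb F_q$, define the MQ problem with uniform polynomials of total degree at most two and a uniform $s\in\mathbb F_q^n$.

**Corollary 5.3.** *Let $q=2^r$. Under the hypotheses of Corollary 5.1, the MQ problem over $\mathbb F_q$ with $n$ variables and $m$ equations is $\omega(\log n)$-secure whenever $rm\le n^\theta$.*

The assumption is still the binary one. No decoding problem over $\mathbb F_q$ is involved.

## 6 Concluding remarks

We have deduced the average-case hardness of MQ over $\mathbb F_2$ from low-noise quasi-cyclic decoding, for all numbers of equations between $n$ and $n^{2-\varepsilon}$. Cryptographic schemes whose security reduces to uniformly random MQ in this range can therefore be based, asymptotically, on a code-based assumption. Our results do not concern schemes such as Oil and Vinegar, whose public keys have additional hidden structure.

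Three questions are left open. The first is whether unstructured LPN suffices. It would provide the samples (4.2), so the ring is needed only for Proposition 3.2 with $d=m$. The second is whether the noise can be raised to the level $\sqrt N$ used in HQC. The third is the case of odd characteristic.

## Appendix: Proofs

### A.1 Proof of Lemma 3.1

Fix a distinguisher $\mathcal D$. For a law $\pi$ on the domain of $L_a$, put
$$\Delta(\pi)=\mathbb E\,\mathcal D(a,L_a\zeta)-\mathbb E\,\mathcal D(a,U),\qquad\zeta\sim\pi.$$
This is an affine function of $\pi$, bounded by one in absolute value.

Let $\pi_\xi$ be the law of $\xi$. For a fixed vector $z$, adding $L_az$ to the second input is a polynomial-size operation that preserves the law of $(a,U)$. By the hypothesis and averaging over $z$, we have $|\Delta(\pi_\xi*\pi)|\le\epsilon:=n^C2^{-\lambda}$ for every law $\pi$.

Write $\pi_\xi=(1-p)\pi_1+p\pi_0$, where $\pi_1$ is the law conditioned on $E$ and $p\le1/4$. Put $\delta_k=\sup_\pi|\Delta(\pi_1^{*k}*\pi)|$. Since $\pi_1=(\pi_\xi-p\pi_0)/(1-p)$,
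$$\delta_k\le\frac{\epsilon+p\,\delta_{k-1}}{1-p}\le\frac43\epsilon+\frac13\delta_{k-1}.$$
As $\delta_0\le1$, we get $\delta_\lambda\le2\epsilon+3^{-\lambda}$. ∎

### A.2 Proof of Proposition 3.1

Put $\tau=t/N$. Let $Z$ be a set of at most $N/(4t)$ of the $2N$ coordinates of a pair $(u,v)$. A $\Pi(\tau)$ pair vanishes on $Z$ with probability at least $3/4$, and its other coordinates are independent of this event. Lemma 3.1 therefore gives
$$(a,au+v)\approx(a,U)\quad\text{if $(u,v)$ is zero on $Z$ and has law $\Pi(\lambda\tau)$ off $Z$.}\tag{A.1}$$
Because $\rho\le1/4$, this applies to every $Z$ with $|Z|\le9\lambda td$.

*Step 1: a secret of bounded degree.* Let $p$ have law $\Pi(\lambda\tau)$ on $\mathcal P_{N-2d+1}$, and independently let $q$ have law $\Pi(\lambda\tau)$ on $R_N$. Only $2d-1$ coordinates are omitted, so (A.1) gives $(a,ap+q)\approx(a,U)$.

The total weight of $(p,q)$ is dominated by a Poisson variable of mean $2\lambda t$. It exceeds $8\lambda t$ with probability at most $\exp\{2\lambda t(e-1)-8\lambda t\}\le2^{-\lambda}$. From now on we condition on the total weight being at most $8\lambda t$, which preserves the relation $\approx$.

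For $c\in\{0,1\}$, put $p_c=p+cX^{N-d}$ and $b_c=ap_c+q$. Then $b_1=b_0+aX^{N-d}$, so
$$(a,b_0)\approx(a,U)\approx(a,b_1).\tag{A.2}$$

*Step 2: many samples.* For $y,y'\in R_N$, let $[y,y']$ be the constant coefficient of $yy'$. The bits $[y,X^k]$, for $0\le k<N$, are the coefficients of $y$ in a permuted order. Put $W(y)=([y,X^k])_{0\le k<d}$.

Given $(a,b)$, draw independent pairs $(u_i,v_i)$ of law $\Pi(\lambda\tau)$, for $i\le K$, and set $a_i=au_i+v_i$. Let $h_i$ be the restriction of $[a_i,\cdot\,]$ to $\mathcal P_{N-d}$. Output
$$O(a,b)=\big(h_i,\ W(bu_i)\big)_{i\le K}.$$
For $b=b_c$ we have $bu_i=a_ip_c+v_ip_c+u_iq$. Since $X^kp\in\mathcal P_{N-d}$ for $k<d$, it follows that
$$W(b_cu_i)=H(h_i,p)+c\,W(a_iX^{N-d})+f_i^c,\qquad f_i^c:=W(v_ip_c+u_iq).\tag{A.3}$$

Fix $c$ and $(p,q)$. The vector $f_i^c$ depends only on the coordinates of $(u_i,v_i)$ in a set $Z$ that does not depend on $i$ and satisfies
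$$|Z|\le d(8\lambda t+1)\le9\lambda td.$$
Given $(p,q)$, the $f_i^c$ are thus independent, and each is nonzero with probability at most $\lambda\tau|Z|\le\rho$. Hence $f:=(f_i^0)_{i\le K}$ is $\rho$-sparse.

Now fix also the coordinates in $Z$ of all the pairs $(u_i,v_i)$. This fixes all the $f_i^c$. The remaining coordinates are independent, with law $\Pi(\lambda\tau)$. The fixed coordinates add to each $a_i$ a term computable from $a$. By (A.1) and a hybrid argument over $i$, we have $(a_1,\dots,a_K)\approx U$.

In (A.3) we may therefore replace the $a_i$ by uniform elements independent of $(p,f^c)$. After this replacement, $h_i$ and $W(a_iX^{N-d})$ are uniform and independent, because they read disjoint sets of coefficients of $a_i$. Consequently
$$O(a,b_0)\approx\big(h_i,H(h_i,p)+f_i\big)_{i\le K},\qquad O(a,b_1)\approx U,$$
where the $h_i$ in the first relation are uniform and independent of $(p,f)$. By (A.2), $(h_i,H(h_i,p)+f_i)_{i\le K}\approx U$.

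*Step 3: a uniform secret.* Draw a uniform $\sigma'\in\mathcal P_{N-2d+1}$, and add $H(h_i,\sigma')$ to the second component of the $i$-th sample. This preserves the uniform law. It replaces $p$ by $\sigma=p+\sigma'$, which is uniform and independent of $f$ and of the $h_i$. ∎

### A.3 Proof of Proposition 3.2

Let $D=\lceil\log M\rceil+2$. We have $D\ge4$, since $N\ge36d$. The number of irreducible polynomials of degree $D$ over $\mathbb F$ is at least
$$(2^D-2^{D/2+1})/D\ge2^{D-1}/D\ge M/D.$$
Take $\lfloor M/D\rfloor$ of them, together with the power of $X$ of degree $M-D\lfloor M/D\rfloor$. These polynomials are pairwise coprime, each has degree at most $D$, and their product $g$ has degree $M$.

Let $\Phi:\mathcal P_M\to\mathbb F^M$ list the coefficients of the residues modulo these factors. By the Chinese remainder theorem, $\Phi$ is a linear bijection. Define
$$\Psi(\alpha,\beta)=\Big(\big\langle\alpha,\ \Phi(X^k\,\Phi^{-1}\beta\bmod g)\big\rangle\Big)_{0\le k<d}.$$
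In the coordinates $\Phi$, multiplication by $X^k$ modulo $g$ is block diagonal, with one block for each factor. So $\Psi$ involves only products $\alpha_\mu\beta_\nu$ with $\mu$ and $\nu$ in the same block. There are at most $MD\le M(\log M+3)$ such pairs.

Every functional on $\mathcal P_M$ is $h_\alpha=\langle\alpha,\Phi(\cdot)\rangle$ for a unique $\alpha$, and $h_\alpha$ is uniform exactly when $\alpha$ is. If $\sigma\in\mathcal P_{M-d+1}$ and $k<d$, then $X^k\sigma$ has degree less than $M$. No reduction modulo $g$ takes place, so $H(h_\alpha,\sigma)=\Psi(\alpha,\Phi\sigma)$. Proposition 3.1 now reads
$$\big(\alpha_i,\Psi(\alpha_i,\Phi\sigma)+f_i\big)_{i\le K}\approx U.$$
Add $\Psi(\alpha_i,\beta')$ to the second component of the $i$-th sample, with $\beta'$ uniform in $\mathbb F^M$. Then $\beta=\Phi\sigma+\beta'$ is uniform and independent of $f$ and of the $\alpha_i$. ∎

### A.4 Proof of Theorem 5.1

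*Step 1: the event.* Let $S_{\mathcal I}$ and $S_{\mathcal J}$ be the sets of indices with $e_i=1$ in $\mathcal I$ and in $\mathcal J$. Let $\mathcal E$ be the event that the following three conditions hold.

1. No $(\mu,\nu)\in\Gamma$ has errors both at $\mu\in\mathcal A$ and at $\nu\in\mathcal B$. No triple of $\mathcal G$ has two or more errors, and $\mathcal T$ has none.
2. $\rho\,|S_{\mathcal I}|\le1/4$.
3. For all $j\in S_{\mathcal J}$ and $l\le\lambda$, the sequence $f^{(j,l)}$ vanishes on $S_{\mathcal I}$.

On $\mathcal E$, every term of (4.3) vanishes at $s$. The event depends only on $e$ and the $f^{(j,l)}$, so it is independent of $s$ and of the $w_i$.

A union bound for conditions 1 and 3, and Markov's inequality for condition 2, give
$$\Pr(\mathcal E^c)\le(|\Gamma|+3m)\eta^2+\lambda\eta+8n\eta\rho+4\lambda n^2\eta^2\rho.$$
We have $9/n\le\eta\le18\lambda^2t_1^2/n$ and $|\Gamma|+3m\le6N_2\log n$. The upper bound in (4.1) makes the first term $O(1/C_0)$. The second is $O(1/C_0)$ because $n\ge C_0\lambda^5t_1^4$. The third is at most the fourth, which is $O(1/C_0)$ by the lower bound in (4.1). So $\Pr(\mathcal E)\ge1/2$ when $C_0$ is large.

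For the rest of the proof, fix $s$ and a vector $e$ satisfying conditions 1 and 2, and condition on condition 3. It suffices to prove the claim under this conditioning, with constants that do not depend on $(s,e)$.

*Step 2: a pseudorandom array.* Let $\alpha_i$, for $i\in\mathcal I$, and $\beta_j$, for $j\in\mathcal J$, be independent and uniform in $\mathbb F^M$. Put
$$T_{ij}=\Psi(\alpha_i,\beta_j)+F_{ij}\in\mathbb F^m.$$
We claim that $(T_{ij})_{i,j}\approx U$.

The columns $F_{\cdot j}$ remain independent under the conditioning. For $j\notin S_{\mathcal J}$, the column is a sum of $\lambda$ independent copies of $f$. For $j\in S_{\mathcal J}$, it is a sum of $\lambda$ independent copies conditioned to vanish on $S_{\mathcal I}$. By condition 2, that event has probability at least $3/4$.

Apply Lemma 3.1 with $a=(\alpha_i)_i$, $\xi=(\beta,f)$ and $L_a\xi=(\Psi(\alpha_i,\beta)+f_i)_i$. Its hypothesis is Proposition 3.2. The conditioning does not involve $\beta$, and a sum of independent uniform vectors is uniform. Thus $(a,T_{\cdot j})\approx(a,U)$ for each $j$. A hybrid argument over the columns proves the claim.

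*Step 3: the quadratic coefficients.* Substitute $z=x+s$, so that $\ell_i=\langle w_i,z\rangle+e_i$. Write the multilinear expansion of $Q$ in $z$ as $Q^{(2)}+Q^{(1)}+Q^{(0)}$, by degree. We know that $Q^{(0)}=Q(s)=0$. The errors $e_i$ do not affect $Q^{(2)}$.

For an index set $\mathcal K$, let $w_{\mathcal K}$ be the matrix with rows $w_i$, $i\in\mathcal K$. The $2n\times n$ matrices $w_{\mathcal I}$ and $w_{\mathcal J}$ both have rank $n$, except with probability at most $2^{1-n}$. Fix two such matrices. The independent uniform matrices $w_{\mathcal A}$ and $w_{\mathcal B}$ can then be generated as
$$w_{\mathcal A}=\sum_{i\in\mathcal I}\alpha_iw_i^\top,\qquad w_{\mathcal B}=\sum_{j\in\mathcal J}\beta_jw_j^\top.$$
By bilinearity, the first two parts of (4.3) together have the same degree-two part as
$$\sum_{i\in\mathcal I,\,j\in\mathcal J}T_{ij}\,\langle w_i,z\rangle\langle w_j,z\rangle.$$
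If $T$ were uniform, this expression would be $\sum_{k,k'}\widetilde T_{kk'}z_kz_{k'}$ with $\widetilde T=w_{\mathcal I}^\top Tw_{\mathcal J}$ uniform, because both matrices have full column rank. Its multilinear coefficients $\widetilde T_{kk'}+\widetilde T_{k'k}$, for $k<k'$, would then be uniform and independent. The majority terms are independent of $T$. Step 2 therefore gives $Q^{(2)}\approx U$.

*Step 4: the linear coefficients.* Over $\mathbb F$,
$$\mathrm{Maj}(y_1,y_2,y_3)=(y_1+y_3)(y_2+y_3)+y_3.$$
For each $k$, the three vectors
$$w_{(k,1)}+w_{(k,3)},\qquad w_{(k,2)}+w_{(k,3)},\qquad w_{(k,3)}$$
are independent and uniform. With the first two held fixed, the third enters $Q$ only through the summand $\langle w_{(k,3)},z\rangle$ of the $k$-th equation. Hence $Q^{(1)}$ is uniform and independent of $Q^{(2)}$.

So, as a function of $z$, the map $Q$ is indistinguishable from a uniform element of $\mathcal Q_{n,m}$ with zero constant term. Substituting back $x=z+s$ gives $(s,Q)\approx(s,Q^*)$. ∎

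### A.5 Proof of Theorem 5.2

*Step 1: recovering the planted solution.* Let $\mathcal S$ have size at most $2^\lambda-n^C$, with $C$ large enough, and suppose that $\Pr(\mathcal S(Q^*)=s)=\delta$. By Theorem 5.1, Algorithm 1 accepts the samples (4.2) with probability at least $(\delta-n^C2^{-\lambda})/2$.

On uniform input, the bits $b_i$ with $i\in\mathcal T$ are independent of $\hat x$ and of the $w_i$. The algorithm then accepts with probability $2^{-\lambda}$. By (4.2), after increasing $C$,
$$\delta\le n^C2^{-\lambda}.\tag{A.4}$$
If $y$ is uniform, $(Q^*+y,y,s)$ has the law of $(P,P(s),s)$. So (A.4) also bounds the probability of recovering $s$ from $(P,P(s))$.

*Step 2: finding any solution.* Let $m\ge n$, and let $V$ be the number of solutions of $P(x)=P(s)$. For $x\ne s$, the vector $P(x)+P(s)$ is uniform. Hence $\mathbb EV\le1+2^{n-m}\le2$.

Given $(P,P(s))$, the vector $s$ is uniform among the solutions. Suppose that a circuit finds a solution on an event $G$ of probability $\delta$. By the Cauchy–Schwarz inequality, it outputs $s$ with probability
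$$\mathbb E[\mathbf 1_G/V]\ge\delta^2/\mathbb EV\ge\delta^2/2.$$
Together with (A.4), this proves the second assertion.

*Step 3: distinguishing.* We use the theorem of Goldreich and Levin (1989) in the following form. Given $\epsilon>0$ and oracle access to a function that agrees with $r\mapsto\langle r,s\rangle$ on a fraction at least $1/2+\epsilon$ of $\mathbb F^n$, an algorithm running in time $(n/\epsilon)^{O(1)}$ outputs $s$ with probability at least $(\epsilon/n)^{O(1)}$.

Suppose that a circuit of size $S$ has advantage $\delta$ for $\mathrm{MQ}(n,m)$. By the hybrid argument, there are an index $k$ and a deterministic circuit $\mathcal R$ of size $S+n^{O(1)}$ that predicts $P_k(s)$ from $P$ and $P_1(s),\dots,P_{k-1}(s)$ with probability at least $1/2+\delta/m$.

Given $(P,y)$ with $y=P(s)$, and given $r\in\mathbb F^n$, let $P^r$ be $P$ with $P_k$ replaced by $P_k+\langle r,\cdot\rangle$. The pair $(P^r,s)$ is uniform, and $P^r_k(s)=y_k+\langle r,s\rangle$. Hence
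$$\mathcal R(P^r,y_1,\dots,y_{k-1})+y_k=\langle r,s\rangle$$
with probability at least $1/2+\delta/m$ over $(P,s,r)$. For a fraction at least $\delta/(2m)$ of the pairs $(P,s)$, the probability over $r$ is at least $1/2+\delta/(2m)$.

Since $m\le n^2$, the Goldreich–Levin theorem gives a circuit of size $S\,(n/\delta)^{O(1)}$ that recovers $s$ with probability at least $(\delta/n)^{O(1)}$. If $S\le2^{c_0\lambda}$ and $\delta\ge2^{-c_0\lambda}$, this contradicts (A.4) when $c_0$ is small and $C_0$ is large. ∎

### A.6 Proofs of the corollaries

*Corollary 5.1.* We may assume that $\theta\ge1$. Fix $\kappa>0$ with $13\kappa<2-12\gamma+8\gamma^2-\theta$. Choose admissible lengths
$$N_1\in[n/2,n],\qquad N_2\in[x/2,x],\qquad x=n^{2-4\gamma-5\kappa}.$$
Then $N_2\ge n$ for large $n$. Put $t_i=N_i^\gamma$ and $\lambda=\lfloor\min\{\lambda(N_1),\lambda(N_2),n^\kappa\}\rfloor$.

The upper bound in (4.1) holds for large $n$, because $N_2\lambda^4t_1^4\le n^{2-\kappa}$. For the lower bound,
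$$\frac{N_2}{\lambda^7t_1^4t_2^2}\ \ge\ \tfrac12\,n^{(2-4\gamma)(1-2\gamma)-4\gamma-12\kappa}\ \ge\ \tfrac12\,n^{\theta+\kappa}\ \ge\ C_0m.$$
Finally, $\lambda=\omega(\log n)$ in general, and $\lambda=n^{\Omega(1)}$ when $\lambda(N)=N^{\Omega(1)}$. Theorem 5.2 applies. ∎

*Corollary 5.2.* Repeat the argument with $x=n^2/\log^{4c+10}n$, $t_i=\log^cN_i$ and $\lambda=\lfloor\min\{\lambda(N_1),\lambda(N_2),\log^2n\}\rfloor$. Then
$$N_2\lambda^4t_1^4\log n=O(n^2/\log n),\qquad \frac{N_2}{\lambda^7t_1^4t_2^2}=\Omega\big(n^2/\log^{10c+24}n\big).$$
So (4.1) holds for large $n$. ∎

*Corollary 5.3.* Take a binary instance $(P,y)$ with $rm$ equations. Using a basis of $\mathbb F_q$ over $\mathbb F$, group it into $m$ multilinear polynomials with uniform coefficients in $\mathbb F_q$, and a vector $y'\in\mathbb F_q^m$.

To the $k$-th polynomial add $\sum_i\vartheta_{ki}(x_i^2+x_i)$, with independent uniform $\vartheta_{ki}\in\mathbb F_q$. The result $P'$ is uniform among maps of degree at most two, and the values on $\{0,1\}^n$ are unchanged. Put $P''(x)=P'(x+w)$, with $w$ uniform in $\mathbb F_q^n$.

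The map $P''$ is uniform and independent of $(s,w)$. If $y=P(s)$, then $y'=P''(s+w)$, where $s+w$ is uniform and independent of $P''$. If $y$ is uniform, then $y'$ is uniform and independent of $P''$. A distinguisher over $\mathbb F_q$ thus gives one for $\mathrm{MQ}(n,rm)$, and Corollary 5.1 applies. ∎

### A.7 Errors of fixed weight

Let $\omega\ge1$ satisfy $\omega^2\le N/2$. Suppose that the fixed-weight problem of Section 2.3 is $\lambda$-secure, for an integer $\lambda\le N$. We show that $\mathrm{QC}(N,9\lambda\omega)$ is $(\lambda-O(\log N))$-secure.

Write $u=u'+u''$ and $v=v'+v''$, where $u',v'$ have law $\Pi(8\lambda\omega/N)$ and $u'',v''$ have law $\Pi(\lambda\omega/N)$, all independent. Each of $u'$ and $v'$ is a sum of independent uniform monomials, whose number is Poisson with mean $8\lambda\omega$. Except with probability $2e^{-4\lambda\omega}$, both numbers are at least $\lambda\omega$.

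Split the first $\lambda\omega$ monomials of each sum into $\lambda$ groups of size $\omega$, and pair the groups of $u'$ with those of $v'$. A given pair has no repetition within either of its groups with probability at least $1-\omega^2/N\ge1/2$. So some pair has none, except with probability $2^{-\lambda}$.

Condition on the index of the first such pair. That pair is then a uniform pair of vectors of weight $\omega$, independent of all the other monomials. By hypothesis, we may replace its syndrome by a uniform element of the prescribed parity. The parity of $v''$ has bias $e^{-2\lambda\omega}$, so adding $v''$ brings this element within statistical distance $e^{-2\lambda}$ of uniform. Adding the remaining terms, which are independent of these given $a$, does not increase the distance. This proves the claim.

Security is preserved when $t$ increases, since one can add independent noise. Taking $\lambda\le\log^2N$ and $\omega=\lfloor N^{\gamma'}\rfloor$ with $\gamma'<1/2$ gives Assumption 2.1 for every $\gamma>\gamma'$. ∎
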